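\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[a4paper]{geometry}
\numberwithin{equation}{section}
\renewcommand{\epsilon}{\varepsilon}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cP}{\mathcal P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cX}{\mathcal X}
\newcommand{\cG}{\mathcal G}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\step}[1]{\smallskip\noindent$\rhd$ \textbf{\textsf{#1}}}
\newtheoremstyle{dash}{3pt}{3pt}{\itshape}{}{\sffamily\bfseries}{}{0.5em}{#2. #1 --}
\theoremstyle{dash}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newenvironment{Dem}[1][\unskip]{\par\smallskip\noindent\textbf{\textsf{Proof #1 --}} }{\hfill$\rhd$\par\smallskip}

\title{Ultracontractivity of the $\Phi^4_3$ dynamics on closed Riemannian $3$-manifolds}
\author{Claude}
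\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Bailleul proved that the $\Phi^4_3$ dynamics on a closed Riemannian $3$-manifold has exactly one invariant probability measure $\mu$. We show that $\mu$ is reversible and that the transition probabilities have a continuous density $p_t$ with respect to $\mu$, with $e^{-C/t^2}\le p_t\le e^{C/t^2}$ everywhere for $t\le 1$. The exponent $2$ is optimal on both sides. As $t\to\infty$ the density converges uniformly to $1$, at the rate given by the spectral gap. In particular the generator has discrete spectrum and $\mu$ satisfies a logarithmic Sobolev inequality.
\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a closed Riemannian manifold of dimension $3$ and let $\xi$ be a white noise on $\mathbb R\times M$. Put $\cL=\partial_t-\Delta+1$ and $Q_t=e^{t(\Delta-1)}$. Bailleul, Dang, Ferdinand \& T\^o \cite{BDFT} gave a meaning to the stochastic quantization equation
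\begin{equation}\label{SPDE}
\cL u=-u^3+\sqrt2\,\xi
\end{equation}
as the limit, when $r\downarrow0$, of the case $f=0$ of
\begin{equation}\label{Reg}
\cL u=-N_r(u)+\sqrt2\,Q_r\xi+f,\qquad N_r(u)=u^3-3(a_r-b_r)u.
\end{equation}
Here $a_r=r^{-1/2}/(4\sqrt2\,\pi^{3/2})$ and $b_r=|\log r|/(16\pi^2)$; we call $f$ the \emph{forcing}. Fix a sufficiently small $\epsilon>0$ and let $\cX$ be the closure of the smooth functions in the Besov--H\"older space $C^{-1/2-\epsilon}(M)$. The limit dynamics defines a Markov semigroup $(\cP_t)_{t\ge0}$ on $\cX$. It has an invariant probability measure by \cite{BDFT}, and the main theorem of Bailleul \cite{B} says that it has only one, the $\Phi^4_3$ measure of $M$. We prove that the law of the solution at any positive time is comparable to that measure, with constants that do not depend on the initial condition.

\begin{thm}\label{Main}
The semigroup $(\cP_t)_{t\ge0}$ has a unique invariant probability measure $\mu$. For each $t>0$ there is a continuous symmetric function $p_t$ on $\cX\times\cX$ such that $\cP_t(\phi,d\psi)=p_t(\phi,\psi)\,\mu(d\psi)$ for every $\phi\in\cX$. Moreover the following hold, for some positive constants $c,C,t_0$.
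\begin{itemize}
\item[(a)] For all $0<t\le1$ and all $\phi,\psi\in\cX$,
\[
e^{-C/t^2}\le p_t(\phi,\psi)\le e^{C/t^2}.
\]
\item[(b)] The generator is self-adjoint in $L^2(\mu)$, with discrete spectrum and a spectral gap $\Lambda>0$. For all $t\ge1$,
\[
e^{-\Lambda t}\le\sup_{\phi,\psi}|p_t(\phi,\psi)-1|\le Ce^{-\Lambda t}.
\]
\item[(c)] Both bounds in \emph{(a)} have the right order: $\sup p_t\ge e^{c/t^2}$ and $\inf p_t\le e^{-c/t^2}$ for $0<t\le t_0$.
\end{itemize}
\end{thm}

A \emph{cylinder function} is a function $F(\phi)=F_0(\langle\phi,g_1\rangle,\dots,\langle\phi,g_n\rangle)$ with $g_i\in C^\infty(M)$ and $F_0\in C_b^\infty(\mathbb R^n)$. We write $\nabla F$ for its gradient in $L^2(M)$.

\begin{cor}\label{LSI}
There is a constant $C$ such that, for all cylinder functions $F$ and all $0<s\le1$,
\[
\mathrm{Ent}_\mu(F^2)\le C\int\|\nabla F\|_{L^2}^2\,d\mu,\qquad
\mathrm{Ent}_\mu(F^2)\le s\int\|\nabla F\|_{L^2}^2\,d\mu+\frac{C}{s^2}\int F^2d\mu .
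\]
\end{cor}

The proof has two independent parts. Section \ref{SecDensity} establishes a Harnack inequality whose constant does not depend on the two initial conditions. Like \cite{B} we use a coupling by change of measure, a method that goes back to Arnaudon, Thalmaier \& Wang \cite{ATW}. Our coupling succeeds almost surely, and the difficulty is to show that its cost is exponentially integrable. For this we write the noise as a typical noise plus a Cameron--Martin shift $k$, and show that the cost grows more slowly than $\|k\|^2$. The same decomposition gives item (c) in Section \ref{SecSharp}. The deterministic estimates used in these two sections are proved in Sections \ref{SecEnergy} and \ref{SecHolder}. The second part is the reversibility of the dynamics, which the approximation \eqref{Reg} does not provide. We obtain it in Section \ref{SecRev} by showing that a reversible approximation is, up to a small error, a solution of \eqref{Reg} with a small forcing.

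The closest earlier results are the following.
\begin{itemize}
\item[--] On a manifold, \cite{B} also obtains exponential convergence in total variation, the strong Feller property and a Harnack-type inequality. The latter contains a term in $\|F\|_\infty$ that accounts for the failure of the coupling, and it is not used there to bound densities. The relation with regularized Gibbs measures and the existence of exponential moments are listed as open in \cite{BDFT}. Section \ref{SecRev} gives a partial answer to the first question (we do not prove that these Gibbs measures are tight), and \eqref{Tails} answers the second.

\item[--] On the flat torus, uniqueness follows from \cite{HM,HSch}, synchronization is proved in \cite{GT}, reversibility comes from lattice approximations \cite{HMat,ZZ}, and quartic tails are due to Hairer \& Steele \cite{HSt}. Bauerschmidt \& Dagallier \cite{BD} proved the logarithmic Sobolev inequality there by means of lattice correlation inequalities. That inequality corresponds to hypercontractivity and does not give bounded densities. Their work and \cite{DHYZ} also reach infinite volume at high temperature. Our constants depend on $M$ and say nothing about that regime.

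\item[--] For equations with a monotone superlinear drift, Harnack inequalities and ultraboundedness are classical; see Liu \cite{Liu} and Wang's book \cite{W}. Renormalization destroys this monotonicity.
\end{itemize}
To our knowledge the density bounds of Theorem \ref{Main} are new on the flat torus as well.

\medskip\noindent\textbf{Notation and quoted results --} We write $\|\cdot\|_p$ for the norm of $L^p(M)$, and set $H=L^2([0,1]\times M)$ and $\theta=\frac12+\epsilon$. For $\alpha<0$ we use the norm $\|g\|_{C^\alpha}=\sup_{0<s\le1}s^{-\alpha/2}\|Q_sg\|_\infty$. We use freely the Gaussian bounds on the heat kernel and its derivatives, the smoothing estimates for $Q_s$, interpolation, and the continuity of the product $C^\alpha\times C^{\alpha'}\to C^\alpha$ for $\alpha<0<\alpha+\alpha'$. The parameter $r$ is always small, and constants do not depend on it unless we say so. For fixed $r$, solutions are mild solutions with $t^{1/4+\epsilon}\|u(t)\|_\infty$ bounded near $0$. We write $u_r(\cdot,\phi)$ for the solution of \eqref{Reg} with $f=0$ and initial condition $\phi$. We take two facts from \cite{BDFT}. The second one is the transform of Jagannath \& Perkowski \cite{JP}, in the form also used in \cite[Sections 1 and 2]{B}.
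\begin{itemize}
\item[(F1)] For $\phi\in\cX$ and $T<\infty$, $u_r(\cdot,\phi)$ converges in probability in $C([0,T],\cX)$ to a Markov process $u(\cdot,\phi)$, whose semigroup is $(\cP_t)$.
\item[(F2)] Let $X$ be the stationary solution of $\cL X=\sqrt2\,Q_r\xi$. There are adapted random fields $Y,\Psi,Z_0,Z_1,Z_2$, depending on $r$, continuous in time and smooth in space, such that the change of variable
\begin{equation}\label{Transform}
u=X+\Psi+e^{-3Y}v
\end{equation}
turns \eqref{Reg} into
\begin{equation}\label{JP}
\cL v=B\cdot\nabla v-Av^3+Z_2v^2+Z_1v+Z_0+e^{3Y}f,
\end{equation}
with $A=e^{-6Y}$ and $B=-6\nabla Y$. The following random variables are tight as $r\downarrow0$:
\[
[\widehat\xi_r]=\sup_{0\le t\le1}\Big(\|X(t)\|_{C^{-1/2-\epsilon/2}}+\|Y(t)\|_{C^{1-\epsilon}}+\|\Psi(t)\|_{C^{1/2-\epsilon}}+\sum_{i=0}^2\|Z_i(t)\|_{C^{-\theta}}\Big).
\]
\end{itemize}
Adding a constant to $b_r$ only modifies $Z_0$ and $Z_1$, so the proofs cover the whole one-parameter family of $\Phi^4_3$ dynamics.

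\section{Bounds on the transition densities}\label{SecDensity}

The main result of this section is the following Harnack inequality.

\begin{thm}\label{Harnack}
There is a constant $C$ such that, for all $0<T\le1$, all $\phi,\psi\in\cX$ and all bounded measurable $F$,
\begin{equation}\label{EqHarnack}
\big(\cP_TF(\psi)\big)^2\le e^{C/T^2}\,\cP_T(F^2)(\phi).
\end{equation}
\end{thm}

We first describe the decomposition of the noise. Let $\omega$ be the restriction of $\xi$ to $[0,1]\times M$. For fixed $r$, the solution $u_r(\cdot,\phi)$ on $[0,1]$ is a pathwise function of $\omega$ alone. Replacing $\omega$ by $\omega+k$, with $k\in H$, amounts to adding the forcing $\sqrt2\,Q_rk$. Fix $R_*$ such that $\PP([\widehat\xi_r]\le R_*)\ge\frac34$ for all small $r$. By Fubini's theorem we can freeze, for each $r$, a realization of the noise at negative times and find a compact set $\cG_r$ of $\omega$'s, of probability at least $\frac12$, on which (F2) holds with $[\widehat\xi_r]\le R_*$. Borell's Gaussian isoperimetric inequality \cite{Bo} gives, for $x\geq 0$,
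\begin{equation}\label{Borell}
\PP\big(\cG_r(x)\big)\ge1-e^{-x^2/2},\qquad \cG_r(x)=\big\{\omega_0+k\,:\,\omega_0\in\cG_r,\ \|k\|_H\le x\big\}.
\end{equation}
On $\cG_r(x)$ we always use the transform \eqref{Transform} built from the frozen past and from $\omega_0$, and we treat $k$ as a forcing. The coefficients of \eqref{JP} are then bounded by deterministic constants. This use of Borell's inequality is borrowed from the theory of Gaussian rough paths \cite{FO,CLL}.

The proof below relies on the pathwise estimates of Theorems \ref{Energy} and \ref{Difference}.

\begin{Dem}[of Theorem \ref{Harnack}]
We build a coupling for fixed $r$, change the measure, and let $r$ go to $0$.

\step{Step 1 -- The coupling.} Write $u=u_r(\cdot,\phi)$. Let $\tilde u$ be the solution of \eqref{Reg} on $[0,T)$, started from $\psi$, with the forcing
\[
h(t)=\mathbf 1_{T/2\le t<T}\,\frac{u(t)-\tilde u(t)}{T-t}.
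\]
(Drifts that blow up at the final time are a classical device; see \cite{W}.) For fixed $r$ this is a reaction-diffusion equation with spatially smooth noise, and the maximum principle excludes explosion before $T$. The process $h$ is adapted. Its cost is $J=\|h\|_H^2$.

\begin{lem}\label{Cost}
On $\cG_r(x)$ one has $\|u(t)-\tilde u(t)\|_2\to0$ as $t\uparrow T$, and
\[
J\le C\big(T^{-2}+T^{-2/3}x^{4/3}+x^{5/3}\big),
\]
with $C$ independent of $r,x,T,\phi,\psi$.
\end{lem}

\begin{Dem}
Let $v,\tilde v$ correspond to $u,\tilde u$. They solve \eqref{JP} with forcings $f=\sqrt2\,Q_rk$ and $f+h$. Let $y\asymp\|v-\tilde v\|_2$, $G=1+\|\nabla v\|_2$ and $\beta\in(1,\frac{17}{16}]$ be as in Theorem \ref{Difference}. Put $E=T^{-1}+x^{4/3}$. Since $h=0$ before $T/2$, Theorem \ref{Energy} gives
\[
y(T/2)^2\le C\big(T^{-1}+T^{1/3}x^{4/3}\big),\qquad\int_{T/2}^TG^2\le CE.
\]
On $[T/2,T)$ we have $e^{3Y}h=(v-\tilde v)/(T-t)$. By Theorem \ref{Difference}, the function $q=y/(T-t)$ satisfies there
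\[
q'\le C\min\Big(G^{3/2}q,\ \frac{G^\beta}{T-t}\Big).
\]
The second bound and H\"older's inequality give
\[
q(t)\le q(T/2)+CE^{\beta/2}(T-t)^{-\beta/2}.
\]
We use this up to time $T-\delta$, where $\delta=\frac12E^{-3}\le T/2$. After that time we use the first bound. As $\int_{T-\delta}^TG^{3/2}\le C\delta^{1/4}E^{3/4}\le C$, it gives $q(t)\le Cq(T-\delta)$. In particular $y(t)\to0$, and
\[
J\le C\int_{T/2}^Tq^2\le C\Big(\frac{y(T/2)^2}{T}+E^\beta\delta^{1-\beta}\Big)\le C\big(T^{-2}+T^{-2/3}x^{4/3}+E^{4\beta-3}\big).
\]
This proves the lemma, because $E\ge1$ and $4\beta-3\le\frac54$.
\end{Dem}

\step{Step 2 -- The change of measure.} By Young's inequality $3J\le CT^{-2}+x^2/4$ on $\cG_r(x)$. So \eqref{Borell} yields
\begin{equation}\label{ExpCost}
\E\big[e^{3J}\big]\le2e^{C/T^2}.
\end{equation}
Novikov's criterion applies. Hence $\xi+h/\sqrt2$ is a white noise under $\mathcal R\,d\PP$, where $\mathcal R=\exp(-\xi(h)/\sqrt2-J/4)$ and $\xi(h)$ is an It\^o integral. By the Cauchy--Schwarz inequality,
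\[
\E[\mathcal R^2]\le\E\big[e^{-2\sqrt2\,\xi(h)-4J}\big]^{1/2}\,\E\big[e^{3J}\big]^{1/2}\le e^{C/T^2}.
\]
Let $\bar u$ solve \eqref{Reg}, started from $\psi$, with the forcing $Q_rh$. Under $\mathcal R\,d\PP$ it has the law of $u_r(\cdot,\psi)$. Therefore
\begin{equation}\label{PreHarnack}
\E\big[F(u_r(T,\psi))\big]^2=\E\big[\mathcal RF(\bar u(T))\big]^2\le e^{C/T^2}\,\E\big[F(\bar u(T))^2\big].
\end{equation}

\step{Step 3 -- Removing the regularization.} We claim that $\|\bar u(T)-u(T)\|_2\to0$ in probability. By (F2) and \eqref{ExpCost} it suffices to work on the event $\{[\widehat\xi_r]\le R,\ J\le R\}$. We now use the transform built from the actual noise, and let constants depend on $R$ and $T$. Theorem \ref{Energy} bounds $v$ and $\tilde v$ in $L^2([T/2,T),H^1)$. Multiplication by $e^{-3Y}$ is bounded from $H^1$ to $H^{1/2}$, so for $0<\delta<T/2$
\[
\int_{T/2}^T\|(1-Q_r)h\|_2\le r^{1/4}\int_{T/2}^{T-\delta}\|h\|_{H^{1/2}}+(R\delta)^{1/2}\le Cr^{1/4}\delta^{-1}+(R\delta)^{1/2}.
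\]
The functions $\tilde v$ and $\bar v$ agree at time $T/2$ and their forcings differ by $(1-Q_r)h$. Take $\delta=r^{1/6}$. Theorem \ref{Difference} and Gronwall's lemma give $\sup_{t<T}\|\tilde v(t)-\bar v(t)\|_2\le Cr^{1/12}$. By Lemma \ref{Cost}, $\tilde u(t)\to u(T)$ in $L^2$ almost surely, and the claim follows.

By (F1) we can now pass to the limit in \eqref{PreHarnack} when $F$ is a cylinder function. These functions are dense in $L^2\big(\cP_T(\phi,\cdot)+\cP_T(\psi,\cdot)\big)$, which gives \eqref{EqHarnack}.
\end{Dem}

We combine Theorem \ref{Harnack} with two facts proved later and independently of it. The semigroup is Feller (Corollary \ref{Feller}), and it is symmetric with respect to some probability measure $\mu$ (Theorem \ref{Rev}).

\begin{Dem}[of Theorem \ref{Main}, except item (c)]
Let $t\le1$ and let $L_t=e^{C/t^2}$ be the constant in \eqref{EqHarnack}. Integrating that inequality against $\mu(d\phi)$ gives $\sup|\cP_tF|^2\le L_t\,\mu(F^2)$. So every $\cP_t(\phi,\cdot)$ has a density $k_t^\phi$ with $\mu\big((k_t^\phi)^2\big)\le L_t$, and $\cP_t$ is a Hilbert--Schmidt operator on $L^2(\mu)$. By symmetry the densities at later times are $k_{t+s}^\phi=\cP_sk_t^\phi$.

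The map $\phi\mapsto k_t^\phi$ is bounded, and weakly continuous by the Feller property. Since $k_t^\phi=\cP_{t/2}k_{t/2}^\phi$ with $\cP_{t/2}$ compact, it is strongly continuous. Thus
\[
p_{2t}(\phi,\psi):=\mu\big(k_t^\phi k_t^\psi\big)=(\cP_tk_t^\phi)(\psi)
\]
is a continuous symmetric version of the density of $\cP_{2t}$, and $p_{2t}\le L_t$.

For the lower bound write $k=k_t^\phi$. Inequality \eqref{EqHarnack} extends to nonnegative $F$. Apply it to $\sqrt k$, take square roots and integrate its left-hand side against $\mu$. This gives $\mu(\sqrt k)^2\le L_t\,p_{2t}(\phi,\psi)$. By H\"older's inequality $1=\mu(k)^3\le\mu(\sqrt k)^2\mu(k^2)$. Hence $p_{2t}\ge L_t^{-2}$, and (a) is proved.

The spectrum is discrete because $\cP_t$ is compact. Since $p_1\ge e^{-C}$, the norm of $\cP_1$ on functions of mean zero is at most $1-e^{-C}$, so $\Lambda>0$. The upper bound in (b) follows from
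\[
p_t(\phi,\psi)-1=\mu\Big((k_{1/2}^\psi-1)\,\cP_{t-1}(k_{1/2}^\phi-1)\Big).
\]
The lower bound holds because the operator with kernel $p_t-1$ has norm $e^{-\Lambda t}$. Finally (b) shows that $\nu\cP_t\to\mu$ for every probability measure $\nu$, so $\mu$ is the only invariant one.
\end{Dem}

\begin{Dem}[of Corollary \ref{LSI}]
Let $\mathcal E$ be the Dirichlet form of $(\cP_t)$. For a symmetric Markov semigroup, the bound $\|\cP_t\|^2_{L^2\to L^\infty}\le L_t$ implies
\[
\mathrm{Ent}_\mu(F^2)\le2t\,\mathcal E(F,F)+(\log L_t)\,\mu(F^2);
\]
see \cite[Theorem 2.2.3]{Da}. Theorem \ref{Rev} gives $\mathcal E(F,F)\le\int\|\nabla F\|_2^2\,d\mu$, which proves the second inequality. The first one follows from Rothaus' lemma \cite[Section 5.1]{BGL}, namely $\mathrm{Ent}_\mu(F^2)\le\mathrm{Ent}_\mu\big((F-\mu(F))^2\big)+2\,\mathrm{Var}_\mu(F)$, and from $\Lambda\,\mathrm{Var}_\mu(F)\le\mathcal E(F,F)$.
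\end{Dem}

\section{Optimality of the short time bounds}\label{SecSharp}

We show that a field of size $N$ has $\mu$-probability at most $e^{-cN^4}$, but survives for a time of order $N^{-2}$. Size is measured by $|\phi|=\|\phi\|_{H^{-3/4}}$, which is a continuous norm on $\cX$.

\begin{Dem}[of item (c) of Theorem \ref{Main}]
Both assertions come from \eqref{Borell}.

\step{Step 1 -- Quartic tails.} On $\cG_r(x)$, estimate \eqref{E1} with $t=1$ and $s=(1+x)^{-1}$ gives $|u_r(1,\phi)|\le C(1+x)^{1/2}$ for every $\phi$. Use \eqref{Borell}, let $r\downarrow0$ and integrate against $\mu(d\phi)$. We get, for all large $N$,
\begin{equation}\label{Tails}
\mu\big(|\phi|\ge N\big)\le e^{-cN^4}.
\end{equation}

\step{Step 2 -- Large fields persist.} Let $N\ge1$ and $t=\sigma N^{-2}$, with $\sigma\in(0,1]$ to be chosen. Put $\phi_r=X(0)+\Psi(0)+Ne^{-3Y(0)}$, computed from the frozen past. This is a deterministic initial condition, and it corresponds to $v(0)=N$. On $\cG_r(N^2)$ we have $\|f\|_H\le\sqrt2N^2$, so \eqref{E2} gives $\int_0^tD(v)\le CN^2$.

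Let $m$ be the weight of Lemma \ref{Weight}. The norm $\|v^3\|_1$ and the $W^{1,1}$ norms of $1,v,v^2$ are at most $CD(v)^{3/4}$. Identity \eqref{Identity} with $\Phi(v)=v$ and Lemma \ref{Duality} therefore give
\[
\Big|\int_Mm(t)v(t)-N\int_Mm(0)\Big|\le C\int_0^t\big(D(v)^{3/4}+\|f\|_2\big)\le C\big(t^{1/4}N^{3/2}+t^{1/2}N^2\big)\le C\sigma^{1/4}N.
\]
Fix $\sigma$ so small that $\int_Mm(t)v(t)\ge cN$. We have $\int_Mmv=\langle u-X-\Psi,me^{3Y}\rangle$, and $me^{3Y}$ is bounded in $C^{7/8}\subset H^{3/4}$. So there is $c_1>0$ such that $|u_r(t,\phi_r)|\ge c_1N$ on $\cG_r(N^2)$, for all large $N$.

For fixed $N$ the $\phi_r$ are bounded in $C^{-1/2-\epsilon/2}$, so they have a limit point $\phi\in\cX$ as $r\downarrow0$. Let $O$ be the open set $\{|\cdot|<c_1N\}$. Corollary \ref{Feller} and \eqref{Borell} give $\cP_t(\phi,O)\le e^{-N^4/2}$, while $\mu(O^c)\le e^{-cN^4}$ by \eqref{Tails}. For large $N$ it follows that
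\[
\inf p_t\le\frac{\cP_t(\phi,O)}{\mu(O)}\le2e^{-N^4/2},\qquad\sup p_t\ge\frac{\cP_t(\phi,O^c)}{\mu(O^c)}\ge\tfrac12e^{cN^4}.
\]
This is the claim, since $N^4=\sigma^2t^{-2}$.
\end{Dem}

\section{Coming down from infinity with a forcing}\label{SecEnergy}

This section is deterministic. We assume that $[\widehat\xi_r]\le R$, and constants depend only on $R$, $M$ and $\epsilon$. The forcings belong to $H$ and are smooth in space, so the computations below are classical. Put
\[
D(v)=1+\|\nabla v\|_2^2+\|v\|_4^4.
\]

\begin{thm}\label{Energy}
Every solution of \eqref{JP} satisfies, on its interval of definition in $[0,1]$,
\begin{align}
\|v(t)\|_2^2&\le C\big(s^{-1}+s^{1/3}\|f\|_H^{4/3}\big)&&(0<s\le t),\label{E1}\\
\int_s^tD(v)&\le C\big(1+\|v(s)\|_2^2+(t-s)^{1/3}\|f\|_H^{4/3}\big)&&(0\le s<t).\label{E2}
\end{align}
If $f=0$, then also $\|v(t)\|_6\le Ct^{-1/2}$.
\end{thm}

Without forcing, $L^p$ bounds of this kind are proved in \cite{BDFT}. The next estimate is our substitute for monotonicity. Set $\beta=(3+6\epsilon)/(3-2\epsilon)$.

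\begin{thm}\label{Difference}
There is a function $m$ on $[0,1]\times M$, with $C^{-1}\le m\le C$, that has the following property. Let $v,\tilde v$ solve \eqref{JP} with forcings $f,\tilde f$. Put $w=v-\tilde v$, $y=(\int_Mmw^2)^{1/2}$ and $G=1+\|\nabla v\|_2$. Then
\[
\frac12\frac{d}{dt}y^2\le C\min\big(G^{3/2}y^2,\ G^\beta y\big)+\int_Mme^{3Y}(f-\tilde f)\,w.
\]
\end{thm}

\subsection{Two tools}

The first one is a duality estimate, of the type used by Mourrat \& Weber \cite{MW}.

\begin{lem}\label{Duality}
One has $|\langle Z,g\rangle|\le C\|Z\|_{C^{-\theta}}\|g\|_1^{1-\theta}\|g\|_{W^{1,1}}^\theta$.
\end{lem}

\begin{Dem}
Write $Z=Q_\tau Z+\int_0^\tau(1-\Delta)Q_sZ\,ds$ and integrate by parts once in the second term. For $\tau\le1$ this gives
\[
|\langle Z,g\rangle|\le C\|Z\|_{C^{-\theta}}\big(\tau^{-\theta/2}\|g\|_1+\tau^{(1-\theta)/2}\|g\|_{W^{1,1}}\big).
\]
Choose $\sqrt\tau=\|g\|_1/\|g\|_{W^{1,1}}$.
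\end{Dem}

The term $B\cdot\nabla v$ is slightly too rough for an $H^1$ energy estimate. We cancel it with a weight that solves the adjoint equation, as in the relative entropy method \cite{MMP}. The weight is not adapted, which is harmless since it only enters pathwise estimates.

\begin{lem}\label{Weight}
The solution of $\partial_tm+\Delta m-\mathrm{div}(mB)=0$ with $m(1)=1$ satisfies $m\ge C^{-1}$ and $\|m(t)\|_{C^{7/8}}\le C$ on $[0,1]$. If $(\partial_t-\Delta-B\cdot\nabla)w=S$ and $\Phi$ is smooth, then
\begin{equation}\label{Identity}
\frac{d}{dt}\int_Mm\,\Phi(w)+\int_Mm\,\Phi''(w)|\nabla w|^2=\int_Mm\,\Phi'(w)\,S.
\end{equation}
\end{lem}

\begin{Dem}
We have $\|e^{s\Delta}\mathrm{div}(mB)\|_{C^{7/8}}\le Cs^{-15/16-\epsilon/2}\|m\|_{C^{7/8}}$, and this singularity is integrable. Duhamel's formula and Gronwall's lemma give the upper bound. They also give $t_1>0$, depending only on $R$, such that a solution equal to $1$ at some time stays above $\frac12$ during the preceding time interval of length $t_1$. The equation is linear with smooth coefficients, so it preserves order. Iterating gives $m\ge2^{-\lceil1/t_1\rceil}$. For \eqref{Identity}, integrate against $m$ the identity $(\partial_t-\Delta-B\cdot\nabla)\Phi(w)=\Phi'(w)S-\Phi''(w)|\nabla w|^2$.
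\end{Dem}

Since $\frac78>\theta$, we have $\|mZ_i\|_{C^{-\theta}}\le C$. We also have $mA\ge C^{-1}$.

\subsection{Proofs of Theorems \ref{Energy} and \ref{Difference}}

Both proofs start from \eqref{Identity}.

\begin{Dem}[of Theorem \ref{Energy}]
Let $p\in\{2,6\}$ and $D_p=1+\int_M(v^{p-2}|\nabla v|^2+v^{p+2})$, so that $D_2=D(v)$. For $0\le i\le2$, H\"older's inequality gives
\[
\|v^{p-1+i}\|_1\le CD_p^{\frac{p+1}{p+2}},\qquad\|\nabla(v^{p-1+i})\|_1\le C\|v^{p/2-1}\nabla v\|_2\|v^{p/2-1+i}\|_2\le CD_p.
\]
By Lemma \ref{Duality}, $|\langle mZ_i,v^{p-1+i}\rangle|\le CD_p^{1-(1-\theta)/(p+2)}$. This exponent is smaller than $1$, so \eqref{Identity} with $\Phi(v)=v^p$ yields
\[
\frac{d}{dt}\int_Mmv^p+cD_p\le C+C\int_M|v|^{p-1}|f|.
\]
For $p=2$ the last term is at most $\frac c2D_2+C\|f\|_2^{4/3}$. Integrating in time gives \eqref{E2}.

Suppose that $p=2$, or that $p=6$ and $f=0$. Then $n=\int_Mmv^p$ satisfies $n'\le-cn^{1+2/p}+g$ with $g=C(1+\|f\|_2^{4/3})$. The function $\tilde n=n-\int_{t-s}^{\,\cdot}g$ satisfies $\tilde n'\le-c\tilde n_+^{1+2/p}$ on $(t-s,t]$. Hence $n(t)\le Cs^{-p/2}+\int_{t-s}^tg$, which gives the two other bounds.
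\end{Dem}

\begin{Dem}[of Theorem \ref{Difference}]
Take $m$ from Lemma \ref{Weight}. We have
\[
(\cL-B\cdot\nabla)w=-A(3v^2-3vw+w^2)w+Z_2(2v-w)w+Z_1w+e^{3Y}(f-\tilde f),
\]
and $3v^2-3vw+w^2\ge c(v^2+w^2)$. Put $\mathcal D=\int_M\big(|\nabla w|^2+w^2+v^2w^2+w^4\big)$. Each of the functions $w^2$, $w^3$, $vw^2$ has $L^1$ norm at most $Cy\mathcal D^{1/2}$ and $W^{1,1}$ norm at most $C(\mathcal D+G\|w\|_4^2)$. By \eqref{Identity} and Lemma \ref{Duality},
\[
\frac12\frac{d}{dt}y^2+c\mathcal D\le Cy^{1-\theta}\mathcal D^{\frac{1+\theta}2}+CI+\int_Mme^{3Y}(f-\tilde f)w,\qquad I=\big(y\mathcal D^{1/2}\big)^{1-\theta}\big(G\|w\|_4^2\big)^\theta.
\]
Let $\eta>0$ be small. By Young's inequality the first term on the right is at most $\eta\mathcal D+C_\eta y^2$. As $y^4\le C\mathcal D$, it is also at most $2\eta\mathcal D+C_\eta y$. We bound $I$ in two ways.

\smallskip
\emph{-- Using the Laplacian.} The Gagliardo--Nirenberg inequality gives $\|w\|_4^2\le Cy^{1/2}\mathcal D^{3/4}$. Hence
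\[
I\le CG^\theta y^{1-\theta/2}\mathcal D^{1/2+\theta/4}\le\eta\mathcal D+C_\eta G^{\frac{4\theta}{2-\theta}}y^2,
\]
and $4\theta/(2-\theta)\le\frac32$ for small $\epsilon$.

\smallskip
\emph{-- Using the cubic damping.} We also have $\|w\|_4^2\le\mathcal D^{1/2}$. Together with the previous bound this gives $\|w\|_4^2\le Cy^{a/2}\mathcal D^{1/2+a/4}$ for $0\le a\le1$. With $a\theta=4\epsilon/3$ we get
\[
I\le CG^\theta y^{1/2-\epsilon/3}\mathcal D^{1/2+\epsilon/3}\le\eta\mathcal D+C_\eta G^\beta y.
\]
In both cases the multiples of $\mathcal D$ are absorbed by the left-hand side.
\end{Dem}

\section{Stability in stronger norms}\label{SecHolder}

We record the form of the local theory of \cite{JP,BDFT} that we need. With $\gamma=\frac34+\frac{3\epsilon}2$, put
\[
\tn v_t=\sup_{0<s\le t}\big(\|v(s)\|_{C^{-\theta}}+s^\gamma\|v(s)\|_{C^{1+2\epsilon}}\big).
\]

\begin{prop}\label{Stability}
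Assume that $[\widehat\xi_r]\le R$. Let $v$ solve \eqref{JP} with zero forcing and $\|v(0)\|_{C^{-\theta}}\le R$. Then $\tn v_1\le C_R$. If $\bar v$ solves \eqref{JP} with forcing $f$, and $\tn{\bar v}_t\le R'$ for some $t\le1$, then
\[
\tn{\bar v-v}_t\le C_{R,R'}\Big(\|\bar v(0)-v(0)\|_{C^{-\theta}}+\sup_{0<s\le t}s^{5/8}\|f(s)\|_{C^{-3/4}}\Big).
\]
\end{prop}

\begin{Dem}
By interpolation $\|v(s)\|_\infty\le Cs^{-1/4-\epsilon}\tn v_s$ and $\|v(s)\|_{C^{1/2+2\epsilon}}\le Cs^{-1/2-3\epsilon/2}\tn v_s$. Let $\mathcal N(v)$ be the right-hand side of \eqref{JP} without the forcing. The product estimates give
\[
\|\mathcal N(\bar v)(s)-\mathcal N(v)(s)\|_{C^{-\theta}}\le C_R\big(1+\tn v_s+\tn{\bar v}_s\big)^2s^{-4/5}\tn{\bar v-v}_s.
\]
A source term of size $s^{-4/5}$ in $C^{-\theta}$ contributes to the weighted norm at time $t$ through the kernel $\big(1+t^\gamma(t-s)^{-\gamma}\big)s^{-4/5}$. The integral of this kernel over $(0,t)$ is $O(t^{1/5})$. So the fixed point argument bounds $\tn v_{t_1}$ for some $t_1>0$ depending only on $R$. Since $L^6\subset C^{-\theta}$, Theorem \ref{Energy} bounds $\|v(s)\|_{C^{-\theta}}$ for $s\ge t_1/2$. Restarting from those times gives $\tn v_1\le C_R$.

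Let $\delta$ be the quantity in parentheses in the statement. We have
\[
\|Q_{t-s}(e^{3Y}f)(s)\|_{C^{-\theta}}\le C\delta(t-s)^{-1/8}s^{-5/8},\quad\|Q_{t-s}(e^{3Y}f)(s)\|_{C^{1+2\epsilon}}\le C\delta(t-s)^{-7/8-\epsilon}s^{-5/8}.
\]
So the forcing and the initial conditions contribute at most $C\delta$ to $\tn{\bar v-v}_t$. The kernel above is bounded in $L^{6/5}(0,t)$, uniformly in $t\le1$. By H\"older's inequality $\tn{\bar v-v}_{t'}^6\le C\delta^6+C\int_0^{t'}\tn{\bar v-v}_s^6\,ds$ for $t'\le t$, and Gronwall's lemma concludes.
\end{Dem}

Together with (F1) and (F2), the case $f=0$ has the following consequence.

\begin{cor}\label{Feller}
Let $t\le1$. If $r_n\downarrow0$ and $\phi_n\to\phi$ in $\cX$, then $u_{r_n}(t,\phi_n)\to u(t,\phi)$ in probability. Hence, for $F\in C_b(\cX)$, the function $\cP_tF$ is continuous and $\E[F(u_r(t,\cdot))]\to\cP_tF$ uniformly on compact sets.
\end{cor}

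\section{Reversibility}\label{SecRev}

\begin{thm}\label{Rev}
There is a probability measure $\mu$ on $\cX$ with respect to which every $\cP_t$ is symmetric. The associated Dirichlet form satisfies $\mathcal E(F,F)\le\int\|\nabla F\|_2^2\,d\mu$ for all cylinder functions $F$.
\end{thm}

\subsection{A reversible approximation}

Put $K_\tau=Q_\tau-Q_{\tau+2r}$ and $\kappa(\tau)=r/(\tau+r)$. The kernel of $K_\tau$ is symmetric. The Gaussian bounds on the heat kernel (if $\tau\le r$) and on its time derivative (if $\tau>r$) give
\begin{equation}\label{Kernel}
\int_Md(x,y)^\alpha|K_\tau(x,y)|\,dy\le C\kappa(\tau)(\tau+r)^{\alpha/2}\qquad(0\le\alpha\le1,\ 0<\tau\le1).
\end{equation}
Let $X^{:n:}$ be the Wick powers of $X$, taken with respect to its exact variance $\int_{2r}^\infty Q_s(x,x)\,ds=a_r+O(1)$. Define
\[
\Gamma_n(t)=\int_0^1K_\tau X^{:n:}(t-\tau)\,d\tau,\qquad c_r(x)=\E\big[(X^{:2:}\Gamma_2)(t,x)\big],
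\]
\[
\Theta=9\big(X^{:2:}\Gamma_2-c_r\big)+6X\Gamma_3,\qquad\Theta'=3X^{:2:}\Gamma_3-9c_rX.
\]
Lemma \ref{Gauss} in the appendix shows that the smooth functions $c_r$ are uniformly bounded, and that $\Theta,\Theta'$ are small. Consider the equation
\begin{equation}\label{RevEq}
\cL u^\circ=-Q_{2r}\big(N_r(u^\circ)-9c_ru^\circ\big)+\sqrt2\,Q_r\xi.
\end{equation}
It is the Langevin dynamics, with constant mobility $Q_{2r}$, of the probability measure $\mu_r\propto e^{-V_r}\gamma_r$. Here $\gamma_r$ is the centred Gaussian measure with covariance $Q_{2r}(1-\Delta)^{-1}$, which is carried by smooth functions, and
\[
V_r(\phi)=\int_M\Big(\tfrac14\phi^4-\tfrac12(3a_r-3b_r+9c_r)\phi^2\Big).
\]
For fixed $r$, Equation \eqref{RevEq} is globally well posed and $\mu_r$ is reversible for it, by the usual argument. Indeed, write $u^\circ=U+Q_r\chi$, where $U$ solves the linear equation with the same initial condition. Then $\frac d{dt}\|\chi\|_2^2\le C_r(1+\|U\|_4^4)$, so local solutions are global. Let $\Pi_n$ be the projection on the first $n$ eigenfunctions of $\Delta$, and replace $V_r$ by $V_r\circ\Pi_n$. The dynamics then splits into a reversible finite-dimensional diffusion and an independent Ornstein--Uhlenbeck process. For smooth initial conditions the same energy bound lets us send $n$ to infinity. We write $u_r^\circ(\cdot,\phi)$ for the solution of \eqref{RevEq} and $\cP_t^r$ for its semigroup.

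\begin{prop}\label{Close}
For $0<t\le1$ and $R<\infty$, one has $\sup_{\|\phi\|_\cX\le R}\|u_r^\circ(t,\phi)-u_r(t,\phi)\|_\infty\to0$ in probability as $r\downarrow0$.
\end{prop}

\begin{Dem}
Enlarging $R$, we may work on the event where $[\widehat\xi_r]\le R$ and the bounds of Lemma \ref{Gauss} hold. Put
\[
g=-N_r(u^\circ)+9c_ru^\circ,\qquad z(t)=\int_0^tK_{t-s}\,g(s)\,ds,\qquad\bar u=u^\circ+z.
\]
Then $\cL\bar u=g+\sqrt2\,Q_r\xi$. So $\bar u$ solves \eqref{Reg}, started from $\phi$, with the forcing
\begin{equation}\label{Forcing}
f=N_r(u^\circ+z)+g=3\big((u^\circ)^2-a_r+b_r\big)z+3u^\circ z^2+z^3+9c_ru^\circ.
\end{equation}
Let $\bar v$ and $v$ correspond to $\bar u$ and $u_r(\cdot,\phi)$. For fixed $r$ we have $\|\cL(\bar u-u_r)(t)\|_\infty=O(t^{-4/5})$, so $t\mapsto\tn{\bar v-v}_t$ is continuous and tends to $0$ at $0$. Let $t_*$ be the largest time in $(0,1]$ with $\tn{\bar v-v}_{t_*}\le1$. We estimate $f$ on $(0,t_*]$.

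In this proof $a\preceq b$, or $a=O(b)$, means $\|a\|_\infty\le C_R(rs)^{-n_0\epsilon}\,b$. Here $s$ is the earliest of the times $s,t$ that appear in the formula, and $n_0$ is a numerical constant independent of $\epsilon$. We will use the elementary bound
\begin{equation}\label{Conv}
\int_0^t\kappa(t-s)\,s^{-\alpha}ds\le C|\log r|\,(t\wedge r)\,t^{-\alpha}\qquad(0\le\alpha\le\tfrac45).
\end{equation}

\step{Step 1 -- Crude bounds.} Let $\zeta=u^\circ-X$. Comparing the mild formulations of $u^\circ$ and $\bar u$ gives
\[
\zeta(t)=Q_{2r}\big(\Psi+e^{-3Y}\bar v\big)(t)+K_t\big(\phi-X(0)\big).
\]
By Proposition \ref{Stability} we have $\tn{\bar v}_{t_*}\le C_R$. Therefore
\begin{equation}\label{Zeta}
\zeta(t)\preceq t^{-1/4},\qquad\|\zeta(t)\|_{C^{1/2-\epsilon}}\preceq t^{-1/2}.
\end{equation}
Since $X\preceq r^{-1/4}$, we get $u^\circ(t)\preceq(t\wedge r)^{-1/4}$ and $g(t)\preceq(t\wedge r)^{-3/4}$. Then \eqref{Kernel} and \eqref{Conv} give $z(t)\preceq(t\wedge r)^{1/4}$. In particular
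\begin{equation}\label{Early}
f(t)\preceq t^{-1/4}\le r^{1/4}t^{-1/2}\qquad\text{for }t\le r.
\end{equation}

\step{Step 2 -- Expansion of $z$.} Put $\rho(s)=r^{-1/4}s^{-1/2}+s^{-3/4}$. Expanding the cube gives
\begin{equation}\label{gExp}
g(s)=-X^{:3:}(s)-3\zeta(s)X^{:2:}(s)+O(\rho(s)).
\end{equation}
We want to take $\zeta$ out of the integral that defines $z$. We first do so in space, by the dyadic argument of Otto \& Weber \cite{OW}. Write $[Q,\zeta]W=Q(\zeta W)-\zeta\,QW$, so that $[QQ',\zeta]=Q[Q',\zeta]+[Q,\zeta]Q'$. At the fixed time $s$, the function $n(\tau)=\|[Q_\tau,\zeta]X^{:2:}\|_\infty$ tends to $0$ with $\tau$ and satisfies
\[
n(2\tau)\le n(\tau)+C\tau^{1/4-\epsilon/2}\|\zeta\|_{C^{1/2-\epsilon}}\|Q_\tau X^{:2:}\|_\infty.
\]
We have $Q_\tau X^{:2:}\preceq(\tau+r)^{-1/2}$. Summing over dyadic scales gives $n(\tau)\preceq r^{-1/4}s^{-1/2}\le\rho(s)$. Using $K_\tau=K_{\tau/2}Q_{\tau/2}$ and \eqref{Kernel}, we deduce
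\begin{equation}\label{Comm}
[K_\tau,\zeta(s)]X^{:2:}(s)\preceq\kappa(\tau)\rho(s).
\end{equation}
The same factorization gives, at all times in $[-1,1]$,
\begin{equation}\label{KX}
\|K_\tau X^{:n:}\|_\infty\le Cr^{-\epsilon}\kappa(\tau)(\tau+r)^{-n/4}\qquad(n=2,3).
\end{equation}

We turn to the time variable. The bound on $n(\tau)$ and \eqref{gExp} show that $Q_\tau g(s)\preceq(\tau+r)^{-1/2}\rho(s)$. Since $\rho$ is decreasing, for $s<t$ we obtain
\[
\zeta(t)-\zeta(s)=(Q_{t-s}-1)\zeta(s)+\int_s^tQ_{t-s'+2r}\,g(s')\,ds'\preceq(t-s+r)^{1/2}\rho(s).
\]
Combining this with \eqref{gExp}, \eqref{Comm} and \eqref{KX} yields
\[
K_{t-s}\,g(s)=-K_{t-s}X^{:3:}(s)-3\zeta(t)K_{t-s}X^{:2:}(s)+O\big(\kappa(t-s)\rho(s)\big).
\]
Let $t\ge r$ and integrate over $0<s<t$. By \eqref{Conv} the error term contributes $O(r\rho(t))$. The range $t<\tau<1$ in the definition of the $\Gamma_n$ contributes $O(rt^{-3/4})$ to $\Gamma_3+3\zeta\Gamma_2$, by \eqref{KX} and \eqref{Zeta}. Thus
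\begin{equation}\label{zExp}
z(t)=-\Gamma_3(t)-3\zeta(t)\Gamma_2(t)+O\big(r^{3/4}t^{-1/2}\big)\qquad\text{for }t\ge r.
\end{equation}

\step{Step 3 -- The forcing is small.} Let $t\ge r$. By Step 1 and \eqref{Forcing},
\[
f=\big(3X^{:2:}+6X\zeta\big)z+9c_r(X+\zeta)+O\big(r^{1/4}t^{-1/2}\big).
\]
The coefficient of $z$ is $O(r^{-1/2})$. Also $\Gamma_2\preceq r^{1/2}$ by \eqref{KX}, so $X\zeta^2\Gamma_2\preceq r^{1/4}t^{-1/2}$. Inserting \eqref{zExp} therefore gives
\[
f=-\Theta'-\zeta\,\Theta+O\big(r^{1/4}t^{-1/2}\big).
\]
By Lemma \ref{Gauss}, \eqref{Zeta} and \eqref{Early}, we get $\|f(t)\|_{C^{-3/4}}\preceq r^{1/30}t^{-1/2}$ on all of $(0,t_*]$. As $\epsilon$ is small, Proposition \ref{Stability} gives $\tn{\bar v-v}_{t_*}\le C_Rr^{1/40}$. For small $r$ this forces $t_*=1$. The result follows from $u^\circ-u_r=e^{-3Y}(\bar v-v)-z$.
\end{Dem}

\subsection{Proof of Theorem \ref{Rev}}

We do not know that the measures $\mu_r$ are tight, and we get around this by normalizing them on a compact set. The sets $\mathcal B_n=\{\phi\in\cX:\|\phi\|_{C^{-1/2-\epsilon/2}}\le n\}$ are compact in $\cX$ and have positive $\mu_r$-measure. Let $0<t\le1$. Proposition \ref{Close} has two consequences.
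\begin{itemize}
\item[(i)] By Corollary \ref{Feller}, $\cP_t^rF\to\cP_tF$ uniformly on each $\mathcal B_n$, for $F\in C_b(\cX)$.
\item[(ii)] The $L^6$ bound of Theorem \ref{Energy} does not depend on the initial condition, and $L^6\subset C^{-1/2}$. By (F2) there are therefore numbers $\eta_t(n)$, tending to $0$ as $n\to\infty$, such that for all $n'$
\[
\limsup_{r\downarrow0}\ \sup_{\phi\in\mathcal B_{n'}}\cP_t^r(\phi,\mathcal B_n^c)\le\eta_t(n).
\]
\end{itemize}

\step{Step 1 -- The measure.} Fix $n_1$ with $\eta_1(n_1)<\frac12$ and put $\nu_r=\mu_r/\mu_r(\mathcal B_{n_1})$. For $n\ge n_1$ and $r$ small enough, invariance and (ii) give
\[
1=\nu_r(\mathcal B_{n_1})\ge\int_{\mathcal B_n}\cP_1^r(\phi,\mathcal B_{n_1})\,\nu_r(d\phi)\ge\tfrac12\nu_r(\mathcal B_n).
\]
By a diagonal extraction there is a sequence $r\downarrow0$ along which, for every integer $n\geq n_1$, the restriction of $\nu_r$ to $\mathcal B_n$ converges weakly to a measure $\nu^n$. These measures increase with $n$ and have mass in $[1,2]$. So they converge in total variation to a finite nonzero measure $\nu$. Set $\mu=\nu/\nu(\cX)$.

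\step{Step 2 -- Symmetry.} Let $F,G\in C_b(\cX)$ be bounded by $1$. The integral $\int_{\mathcal B_n}F\,\cP_t^r(G\mathbf 1_{\mathcal B_n})\,d\nu_r$ is symmetric in $F$ and $G$. Hence
\[
\Big|\int_{\mathcal B_n}\big(F\,\cP_t^rG-G\,\cP_t^rF\big)\,d\nu_r\Big|\le2\int_{\mathcal B_n}\cP_t^r(\cdot,\mathcal B_n^c)\,d\nu_r.
\]
By (i) and (ii), $|\nu^n(F\,\cP_tG-G\,\cP_tF)|\le4\eta_t(n)$. Letting $n\to\infty$ shows that $\cP_t$ is $\mu$-symmetric for $t\le1$, and thus for all $t$.

\step{Step 3 -- The Dirichlet form.} Let $F$ be a cylinder function, and let $\E_r$ be integration with respect to the stationary solution of \eqref{RevEq} with initial measure $\nu_r$. Let $\mathcal M_t$ be the martingale part of $F(u^\circ(t))$. Its bracket is at most $2\int_0^t\|\nabla F(u^\circ(s))\|_2^2\,ds$. Let $\widehat{\mathcal M}_t$ be the same functional of the path reversed on $[0,t]$. The two drift terms are equal, which gives the Lyons--Zheng decomposition \cite{LZ}
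\[
F(u^\circ(t))-F(u^\circ(0))=\tfrac12\big(\mathcal M_t-\widehat{\mathcal M}_t\big).
\]
The event $S=\{u^\circ(0),u^\circ(t)\in\mathcal B_n\}$ is invariant under time reversal, so
\[
\E_r\Big[\big(F(u^\circ(t))-F(u^\circ(0))\big)^2\mathbf 1_S\Big]\le\E_r\big[\mathcal M_t^2\,\mathbf 1_{u^\circ(0)\in\mathcal B_n}\big]\le2\int_0^t\!\int_{\mathcal B_n}\cP_s^r\big(\|\nabla F\|_2^2\big)\,d\nu_r\,ds.
\]
By (ii), replacing $S$ by $\{u^\circ(0)\in\mathcal B_n\}$ on the left costs at most $8\|F\|_\infty^2\eta_t(n)$ in the limit. Let $r\downarrow0$, using (i), and then $n\to\infty$. We get $\mu\big(F(F-\cP_tF)\big)\le t\int\|\nabla F\|_2^2\,d\mu$. It remains to divide by $t$ and let $t\downarrow0$.\hfill$\rhd$

\appendix
\section{A Gaussian estimate}

\begin{lem}\label{Gauss}
One has $\sup_r\|c_r\|_\infty<\infty$. With probability tending to $1$ as $r\downarrow0$, for all $|t|\le1$, $0\le\tau\le2$ and $1\le n\le3$,
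\[
\|Q_\tau X^{:n:}(t)\|_\infty\le r^{-\epsilon}(\tau+r)^{-n/4},\qquad\|\Theta(t)\|_{C^{-1/4}}+\|\Theta'(t)\|_{C^{-3/4}}\le r^{1/30}.
\]
\end{lem}

\begin{Dem}
Put $\lambda=\sqrt r$. The covariance $C_\tau(x,y)=\E[X(t,x)X(t-\tau,y)]=\int_{\tau+2r}^\infty Q_s(x,y)\,ds$ is symmetric and satisfies $0\le C_\tau\lesssim(d(x,y)+\sqrt{\tau+r})^{-1}$. Let $0<\ell\le2$. If $\varphi\ge0$, $\|\varphi\|_1\lesssim1$ and $\|\varphi\|_\infty\lesssim\ell^{-3}$, it follows that
\begin{equation}\label{Cov}
\iint\varphi(x)\varphi(x')\,C_0(x,x')^n\,dx\,dx'\lesssim(\ell+\lambda)^{-n}\qquad(n=1,2).
\end{equation}
The same holds for $n=3$ with an extra factor $|\log r|$. From now on $\varphi=Q_{\ell^2}(x_0,\cdot)$, so that
\begin{equation}\label{Mom1}
\|\langle X^{:n:}(t),\varphi\rangle\|_{L^2(\PP)}\lesssim|\log r|\,(\ell+\lambda)^{-n/2}\qquad(1\le n\le3).
\end{equation}

Set $G_\tau^j(x,y)=K_\tau(x,y)C_\tau(x,y)^j$ and $g_j(\tau)=\kappa(\tau)(\tau+r)^{-j/2}$. By \eqref{Kernel}, $\int|G_\tau^j(x,y)|\,dy\lesssim g_j(\tau)$. We have $\int_0^1g_j\lesssim\lambda^{2-j}|\log r|$ for $j\le2$, and $\int_0^1g_2\le1$. In particular $c_r(x)=2\int_0^1\!\int G_\tau^2(x,y)\,dy\,d\tau$ is bounded. For $(m,n)=(2,2),(1,3),(2,3)$, Wick's formula writes $\langle X^{:m:}\Gamma_n(t),\varphi\rangle$ as
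\[
\sum_jj!\binom mj\binom nj\int_0^1\!\!\iint\varphi(x)\,G_\tau^j(x,y)\,{:}X(t,x)^{m-j}X(t-\tau,y)^{n-j}{:}\ dx\,dy\,d\tau.
\]
The term of index $j$ lies in the chaos of order $N=m+n-2j$. The only term with $N=0$ is cancelled by $c_r$ in $\Theta$.

\smallskip
\emph{-- Terms with $N\ge2$.} Symmetrization decreases the $L^2$ norm of a kernel. So for fixed $\tau$ the second moment is at most a constant times the integral of $C_0(x,x')^{m-j}C_0(y,y')^{n-j}$ against two copies of the measure $\varphi(x)|G_\tau^j(x,y)|\,dx\,dy$. This product is at most $C\lambda^{2-N}\big(C_0(x,x')^2+C_0(y,y')^2\big)$. Both marginals of the measure, divided by $g_j(\tau)$, satisfy the assumptions of \eqref{Cov}. By Minkowski's inequality in $\tau$, the $L^2(\PP)$ norm of the term is at most
\[
C\lambda^{2-j}|\log r|\,\lambda^{1-N/2}(\ell+\lambda)^{-1}=C|\log r|\,\lambda^{3-\frac{m+n}2}(\ell+\lambda)^{-1}.
\]

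\smallskip
\emph{-- The term with $N=1$.} It appears in $\Theta'$. Together with $-9c_rX$ it gives
\[
18\int_0^1\!\!\iint\varphi(x)\,G_\tau^2(x,y)\big(X(t-\tau,y)-X(t,x)\big)\,dx\,dy\,d\tau.
\]
By \eqref{Cov}, applied to the two marginals, its $L^2(\PP)$ norm is at most $C(\ell+\lambda)^{-1/2}$. For a second bound, use the symmetry of $G_\tau^2$ to write the inner double integral as
\[
\Big\langle X(t-\tau),\int\big(\varphi(x)-\varphi(\cdot)\big)G_\tau^2(x,\cdot)\,dx\Big\rangle+\Big\langle X(t-\tau)-X(t),\ \varphi\int G_\tau^2(\cdot,y)\,dy\Big\rangle.
\]
For any function $\psi$ we have $\E\langle X(t),\psi\rangle^2\le\|\psi\|_2^2$ and $\E\langle X(t-\tau)-X(t),\psi\rangle^2\le2\tau\|\psi\|_2^2$. Moreover $\|\varphi\|_\infty+\|\nabla\varphi\|_\infty\lesssim\ell^{-4}$. With \eqref{Kernel}, the norm is therefore at most $C\ell^{-4}\int_0^1g_2(\tau)\sqrt{\tau+r}\,d\tau\lesssim\lambda\ell^{-4}$. For $\ell\ge\lambda$ we take the geometric mean of the two bounds, with weights $\frac{13}{14}$ and $\frac1{14}$. For $\ell<\lambda$ we keep the first one.

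\smallskip
Altogether,
\begin{equation}\label{Mom2}
(\ell+\lambda)^{1/4}\|\langle\Theta(t),\varphi\rangle\|_{L^2(\PP)}+(\ell+\lambda)^{3/4}\|\langle\Theta'(t),\varphi\rangle\|_{L^2(\PP)}\lesssim\lambda^{1/14}=r^{1/28}.
\end{equation}
By Gaussian hypercontractivity, \eqref{Mom1} and \eqref{Mom2} hold in every $L^p(\PP)$, $p<\infty$. It remains to take suprema over $(t,x_0,\ell)$. Every spatial derivative of $X$ is $\frac13$-H\"older on $[-2,1]\times M$, with a norm whose $L^p(\PP)$ norms grow at most polynomially in $1/r$. So all the above fields are H\"older in $(t,x_0,\ell)$, with a fixed exponent and with norm at most $r^{-C}$, with probability tending to $1$. It thus suffices to control them on a grid with polynomially many points. Markov's inequality with a large $p$ and a union bound do this, at the price of an arbitrarily small power of $r$.
\end{Dem}

\end{document}
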